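\documentclass[12pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm,a4}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\si}{\sigma}
\newcommand{\Ga}{\Gamma}
\newcommand{\De}{\Delta}
\newcommand{\La}{\Lambda}
\newcommand{\Om}{\Omega}
\newcommand{\pa}{\partial}
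\newcommand{\wt}{\widetilde}
\newcommand{\lea}{\lessapprox}
\newcommand{\so}{\mathsf o}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fm}{\mathfrak m}
\newcommand{\tp}{\tilde\psi}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\iip}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\step}[2]{\medskip\noindent{\sc Step #1.}\quad #2\par\nopagebreak}
\numberwithin{equation}{section}

\begin{document}

\title{Periodic solutions of the Gross--Pitaevskii equation along periodic orbits of the $N$-vortex system}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that periodic motions of point vortices are realized, for all time, by smooth time-periodic solutions of the Gross--Pitaevskii equation
\[
i\pa_tu+\De u+\eps^{-2}(1-|u|^2)u=0
\]
with Neumann boundary conditions. The domain is any simply connected polygon whose angles are rational multiples of $\pi$. The orbit is any nondegenerate periodic solution of the $N$-vortex system with strengths $\pm1$. For all $\eps^{-2}$ outside a set of finite measure we find a solution with the same period and exactly $N$ zeros, which stay within $\eps^{2-o(1)}$ of the point vortices. No symmetry is assumed and the motion need not be rigid. The result applies to the choreographies of Bartsch and Dai, for every $N$ and in every convex rational polygon. The main difficulty is the resonance between the vortices and sound waves. It is overcome by a monotonicity property of the linearized operator and by a quantitative form of quantum ergodicity.
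\end{abstract}

\section{Introduction}

Point vortices $z_1(t),\dots,z_N(t)$ of strengths $\Ga_1,\dots,\Ga_N$ in a bounded simply connected domain $\Om\subset\C$ move according to
\[
\Ga_k\dot z_k=-i\nabla_{z_k}H(z),\qquad
H(z)=2\pi\Big(\sum_{j\ne k}\Ga_j\Ga_kG(z_j,z_k)-\sum_k\Ga_k^2h(z_k)\Big).\tag{HS}
\]
Here $G(x,y)=-\frac1{2\pi}\log|x-y|-g(x,y)$ is the Dirichlet Green's function and $h(x)=g(x,x)$ is the Robin function. The factor $2\pi$ only fixes the unit of time. Bartsch and Dai \cite{BD} found periodic solutions of (HS) in general domains, in which $N$ equal vortices chase each other around a critical point of $h$. Many other families followed \cite{BG,BS,Ge}.

System (HS) is a singular limit of field equations, and one wants to know whether its periodic orbits belong to those equations or only to the limit. For the Euler equations the question is raised in \cite[Remark 2.4]{BD}. Periodic vortex patches have since been constructed along the leapfrogging orbit \cite{HHM} and along orbits of a single vortex \cite{HHR}.

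The other classical source of (HS) is the Gross--Pitaevskii equation for a superfluid,
\[
i\pa_tu+\De u+\eps^{-2}(1-|u|^2)u=0\ \text{ in }\R\times\Om,\qquad \pa_\nu u=0\ \text{ on }\R\times\pa\Om.\tag{GP}
\]
Its vortices are zeros of $u$ of degree $\Ga_k=\pm1$. As $\eps\to0$ they obey (HS). This was derived formally by Neu \cite{Ne} and proved by Colliander and Jerrard \cite{CJ} and by Lin and Xin \cite{LX}. Jerrard and Spirn \cite{JS} reached times of order $|\log\eps|$. In the plane, del Pino, Juneman and Musso \cite{DJM} obtained precise expansions on bounded time intervals. The exact solutions that are known to follow (HS) forever come from relative equilibria, for which (GP) becomes elliptic in a moving frame. Examples are travelling pairs \cite{BSa} and rigidly rotating configurations on the sphere \cite{GS} and in the disc \cite{Ve}. Gebhard \cite[Section 1]{Ge} states the case of general periodic orbits as an open problem.

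We solve this problem for nondegenerate orbits in rational polygons and for most $\eps$. There is now no frame in which the equation is elliptic. The moving vortices act as a periodic force on the sound modes of the container, and infinitely many of these modes are nearly resonant. The methods of Craig and Wayne \cite{CW} and Bourgain \cite{Bo} for such small divisors use a small coupling and separation properties of the spectrum of $\De$. Here the potential in the linearized equation has size $\eps^{-2}$, and no separation properties are known for a general polygon.

The proof has three parts. In Section~\ref{sec:red} we construct an almost invariant manifold parametrized by the vortex positions, in the spirit of \cite{Mk}. It carries a periodic approximate solution of arbitrarily high accuracy.

In Section~\ref{sec:mon} we show that every small eigenvalue of the linearized space-time operator increases with $\eps^{-2}$. Avoiding resonances by such a monotonicity is a known device \cite{MM,BB}. The new difficulty is that the derivative of the operator is not positive in the vortex cores. We treat the cores by a virial identity at low frequencies and by local smoothing at high frequencies.

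In Section~\ref{sec:bar} we find, in every dyadic range of energies, a window in which potentials of mean zero hardly couple the eigenfunctions of $\De$. These windows stop the transfer of energy to high frequencies, much like the barriers of Simon and Spencer \cite{SS}. Their existence rests on a polynomial rate in the theorem of Marklof and Rudnick \cite{MR}, including off-diagonal terms; see \cite{HM} for related qualitative results. Section~\ref{sec:proof} concludes with a Galerkin scheme whose truncations are placed at the barriers.

\section{Statement of results}

A \emph{rational polygon} is the interior of a simple closed polygon whose angles are rational multiples of $\pi$. Let $\Ga_k\in\{\pm1\}$, and let $\si$ be a permutation with $\Ga_{\si(k)}=\Ga_k$, possibly the identity. A curve $z$ in $\C^N$ is \emph{$(T,\si)$-periodic} if $z_k(t+T)=z_{\si(k)}(t)$ for all $k$ and $t$. A nonconstant $(T,\si)$-periodic solution $z$ of (HS) is \emph{nondegenerate} if the only $(T,\si)$-periodic solutions of the linearized system are the multiples of $\dot z$.

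Let $f$ be the vortex profile, that is, the increasing solution of
\[
f''+f'/s-f/s^2+(1-f^2)f=0,\qquad f(0)=0,\quad f(\infty)=1 .
\]
It satisfies $f'(0)>0$ and $f(s)=1-\frac1{2s^2}+O(s^{-4})$, and the expansion may be differentiated \cite{HH}. Fix a conformal map $\Phi$ of $\Om$ onto the unit disc. For $a\in\Om^N$ define the multivalued harmonic function $\theta=\theta_a$ by
\[
e^{i\theta_a}=\prod_k\Big(\frac{\Phi_k}{|\Phi_k|}\Big)^{\Ga_k},\qquad
\Phi_k=\frac{\Phi-\Phi(a_k)}{1-\overline{\Phi(a_k)}\,\Phi}.
\]
Throughout, $\De$ is the Neumann Laplacian and $D(\De)$ is its domain in $L^2(\Om)$.

\begin{Thm}\label{thm}
Let $\Om$ be a rational polygon and let $z$ be a nondegenerate $(T,\si)$-periodic solution of {\rm(HS)} with $\Ga_k\in\{\pm1\}$. There is a set $\cC\subset(1,\infty)$, whose complement in $(1,\infty)$ has finite Lebesgue measure, such that for $\eps^{-2}\in\cC$ equation {\rm(GP)} has a $T$-periodic solution
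\[
u_\eps\in C^\infty(\R,D(\De))\cap C^\infty(\R\times\Om).
\]
For every $\tau>0$ the following holds, uniformly in $t\in\R$.
\begin{itemize}
\item[a)] The function $u_\eps(t,\cdot)$ has exactly $N$ zeros $z_k^\eps(t)$. They are nondegenerate, have degree $\Ga_k$, and satisfy $|z^\eps_k(t)-z_k(t)|\le C_\tau\eps^{2-\tau}$.
\item[b)] There is a real $T$-periodic function $\Theta_\eps$ such that
\[
\sup_{x\in\Om}\Big|u_\eps(t,x)-e^{-i\Theta_\eps(t)}e^{i\theta_{z(t)}(x)}\prod_kf\Big(\frac{|x-z_k(t)|}\eps\Big)\Big|\le C_\tau\eps^{1-\tau}.
\]
\end{itemize}
\end{Thm}

Let $a_0$ be a nondegenerate critical point of $h$, let $N\ge2$, and let all $\Ga_k=1$. For small $r>0$, \cite[Theorem 2.1]{BD} provides a solution $z^r$ of (HS) with period $T_r=2\pi r^2/(N-1)$ and $z_{k+1}^r(t)=z^r_k(t+T_r/N)$. Its vortices move near $a_0$, approximately on a circle of radius $r$.

\begin{Cor}\label{cor}
Let $\Om$ be a rational polygon and $a_0$ a nondegenerate critical point of $h$. For every $N\ge2$ and all small $r>0$, Theorem~\ref{thm} applies to $z^r$ with $T=T_r/N$. In particular this holds in every convex rational polygon.
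\end{Cor}

\begin{Rem}
a) Every bounded simply connected domain is exhausted by rational polygons, and their Hamiltonians converge locally in $C^\infty$. By the argument in Lemma~\ref{lem:orbit}, a nondegenerate orbit in the given domain persists in the polygons. So after an arbitrarily small change of the container it is realized by (GP).

b) The orbit may be stable or unstable. For $N=1$, a closed regular level curve of $h$ is nondegenerate exactly when the period has nonzero derivative with respect to the level.
\end{Rem}

\begin{Rem}
Rationality is used only for Proposition~\ref{prop:bar}. We have no substitute for that proposition in a general smooth domain, and this case remains open. We make no claim about the excluded values of $\eps$, nor about the Euler equations with smooth vorticity.
\end{Rem}

\section{Preliminaries}

We write $\ka=\eps^{-2}$, $v\cdot w=\mathrm{Re}(\bar vw)$, $\ip{v,w}=\int_\Om v\cdot w$, and $\psi=\psi_1+i\psi_2$. The notation $A\lea B$ means that $A\le C_\tau\eps^{-\tau}B$ for every $\tau>0$. The symbol $\so$ stands for any quantity bounded by $C\eps^c$ with some $c>0$. The parameter $\eps$ is always small.

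In a polygon $D(\De)\subset C^{1/4}(\overline\Om)$, see \cite{Gr}, and the Neumann heat kernel is at most $C/t$ for $t\le1$. Hence the normalized eigenfunctions $-\De\varphi_j=\la_j\varphi_j$ satisfy $\sum_{\la_j\le E}|\varphi_j(x)|^2\le CE$ for $E\ge1$, and
\begin{equation}\label{heat}
\|v\|_\infty\le C_p\big(t^{-1/p}\|v\|_{H^1}+t^{1/2}\|\De v\|_2\big),\qquad 0<t\le1,\ 2\le p<\infty .
\end{equation}

The configuration $a$ ranges over a small $\si$-invariant neighborhood of the orbit. All constructions below commute with $\si$. Put $r_k=|x-a_k|$ and $r=\min_kr_k$, and fix $r_0$ so that the closed discs $\{r_k\le5r_0\}$ are disjoint and lie in $\Om$. Let $\chi$ be a cutoff function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Set
\[
\rho=1+\sum_k\chi(r_k/r_0)\big(f(r_k/\eps)-1\big),\qquad U=\rho e^{i\theta}.
\]
Then $U$ satisfies the Neumann condition, and $\int\rho^2$ does not depend on $a$. Near $a_k$ we use the variable $y=(x-a_k)/\eps$ and write $\theta=\Ga_k\arg y+\vartheta_k$. For $r_k\le r_0$ we have $U=e^{i\vartheta_k}W(y)$, where $W(y)=f(|y|)(y/|y|)^{\Ga_k}$. Since $\theta$ is conjugate to $-2\pi\sum\Ga_kG(\cdot,a_k)$, the vector field of (HS) is $V^H_k=2\nabla\vartheta_k(a_k)$.

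On $H^1(\Om)$ we use the norm
\[
\|v\|^2=\|v\|_{H^1}^2+\ka\|U\cdot v\|_2^2
\]
and its dual norm $\|\cdot\|_*$. The embeddings $H^1\subset L^p$ give
\begin{equation}\label{basic}
\Big\|\frac v{r+\eps}\Big\|_2\lea\|v\|_{H^1},\qquad |\ip{iv,w}|\lea\eps\|v\|\|w\|,\qquad \|qU\|_*\le\eps\|q\|_2\ \text{ for real }q .
\end{equation}
For the second estimate use $\rho^2\,iv\cdot w=(U\cdot v)(iU\cdot w)-(iU\cdot v)(U\cdot w)$ and $\|1-\rho^2\|_2\le C\eps$.

Let $\pa_j$, $1\le j\le 2N$, be the derivatives in the real coordinates of $a$. If the $j$-th coordinate belongs to $a_k$, let $X_j$ be a smooth divergence-free field, depending only on $x-a_k$, which equals the corresponding unit vector for $r_k\le4r_0$ and vanishes for $r_k\ge5r_0$. Put
\[
\beta_j=(\pa_j+X_j\cdot\nabla)\theta,\qquad \cD_j=\pa_j+X_j\cdot\nabla-i\beta_j .
\]
The $\beta_j$ are smooth in $\Om$, and $\pa_j\ip{v,w}=\ip{\cD_jv,w}+\ip{v,\cD_jw}$. A \emph{word} is a finite product of the operators $\cD_j$, $\eps\pa_j$, $\eps\pa_\eps$. By inspection,
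\begin{equation}\label{words}
\cD_jU=0,\quad\text{and every nonempty word applied to $U$ is bounded by }\frac{C\eps}{r+\eps}.
\end{equation}
For a family $v(a,\eps)$ that is smooth inside $\Om$, we write $v=O(\eps^m)$ if $v$ and all words applied to it have norm $\|\cdot\|\lea\eps^m$. We write $O_1(\eps^m)$ and $O_*(\eps^m)$ for the same property in the norms $\|\cdot\|_{H^1}$ and $\|\cdot\|_*$. For functions of $(a,\eps)$ alone, $O(\eps^m)$ refers to all derivatives $\pa_j$, $\eps\pa_\eps$. For example, $i\pa_jU=-\pa_j\theta\,U+i\pa_j\rho\,e^{i\theta}=O_*(\eps)$.

Given a family $u(a)$, a vector field $V(a)$ and a real function $\mu(a)$, define
\begin{align*}
\cR(u,V,\mu)&=-iV\cdot\pa u-\De u+\ka(|u|^2-1)u-\mu u=-iV\cdot\cD u+\cA u,\\
\cA&=-\De+\ka(|u|^2-1)-\mu+iX\cdot\nabla+\beta,\\
Bv&=\cA v+2\ka(u\cdot v)u ,
\end{align*}
where $X=\sum V^jX_j$ and $\beta=\sum V^j\beta_j$. If $\cR=0$ and $\dot a=V(a)$, then $e^{-i\int\mu}u(a(t))$ solves (GP). The operator $B$ is symmetric.

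A direct computation gives
\begin{equation}\label{RU}
\cR(U,V^H,0)=PU+ie^{i\theta}(V^H_k-2\nabla\vartheta_k)\cdot\nabla\rho ,
\end{equation}
where $k$ refers to the nearest vortex and
\[
P=V^H\cdot\pa\theta+|\nabla\theta|^2-\De\rho/\rho+\ka(\rho^2-1).
\]
For $r_k\le r_0$ the function $P$ equals $\Ga_k\nabla\arg(x-a_k)\cdot(2\nabla\vartheta_k-V^H_k)$ plus a smooth function. So it is bounded there. The last term of \eqref{RU} is bounded by $C\eps^2/(r+\eps)^2$.

Let $d$ be the distance to the set consisting of the vertices and the points $a_k$. At a vertex of angle $\phi<2\pi$ one has $|\Phi^{(n)}|\le Cd^{\pi/\phi-n}$. So there is $\al\in(0,\frac14]$ with
\[
|P|+d|\nabla P|\le Cd^{\al-1},
\]
and $\nabla\theta$, $\nabla\beta_j$ are in $L^4$ near $\pa\Om$. These bounds persist under $\pa_j+X_j\cdot\nabla$ and $\eps\pa_\eps$, and under $\eps\pa_j$ where $d\ge\eps$. Define
\[
p=(1-\chi(d/\eps))P,\qquad \mu^0=\frac{\int\rho^2p}{\int\rho^2},\qquad u^0=\Big(1+\frac{\eps^2}2(\mu^0-p)\Big)U .
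\]
We call $\fm(u)=\int|u|^2-\int\rho^2$ the mass defect. A triple $(u,V,\mu)$ is \emph{admissible} if
\[
\|u-u^0\|\lea\eps^{1+\al},\qquad |V-V^H|+|\mu-\mu^0|\lea\eps^\al .
\]

\begin{Lem}\label{lem:first}
The difference $u^0-U$ is $O(\eps)$ and $O_1(\eps^{1+\al})$. Moreover $\fm(u^0)=O(\eps^4)$ and $\cR(u^0,V^H,\mu^0)=O_*(\eps^{1+\al})$. For every admissible triple, $\|\cA U\|_2\lea\eps^\al$ and $\|Bv\|_*\lea\|v\|$.
\end{Lem}

\begin{proof}
We have $\|p\|_2\le C$, $\|\nabla p\|_2\le C\eps^{\al-1}$ and $\|P-p\|_2\le C\eps^\al$. This gives the statements on $u^0-U$ and $\fm$. By \eqref{basic} and \eqref{RU}, the function $\cR_1=\cR(U,V^H,0)-pU$ is $O_*(\eps^{1+\al})$, and $\|\cR_1\|_2\le C\eps^\al$. For the triple $(u^0,V^H,\mu^0)$,
\[
\cA U=\cR_1+\Big((1-\rho^2)(p-\mu^0)+\frac{\eps^2}4\rho^2(p-\mu^0)^2\Big)U ,
\]
and the bracket has $L^2$ norm at most $C\eps$. Since $\ka(1-\rho^2)\le C(r+\eps)^{-2}$, the operator $\cA$ has norm $\lea1$ from $H^1$ to its dual. So the remaining terms $\cA(u^0-U)-iV^H\cdot\cD(u^0-U)$ of $\cR$ are $O_*(\eps^{1+\al})$. Passing to an admissible triple changes $\ka|u|^2$, and hence $\cA U$, by $\lea\eps^\al$ in $L^2$.
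\end{proof}

Next consider one vortex in the plane. Let
\[
L_0=-\De+\cV_0,\qquad\cV_0w=(f^2-1)w+2(W\cdot w)W,\qquad Q(w)=\int_{\R^2}L_0w\cdot w .
\]
The operator $L_0$ annihilates $iW$ and $b\cdot\nabla W$ for $b\in\R^2$.

\begin{Lem}\label{lem:plane}
For every compactly supported $w\in H^1(\R^2)$ there is $n=ciW+b\cdot\nabla W$ such that, with $\phi=(w-n)/W$,
\[
\|w-n\|_{H^1(|y|<10)}^2+\int_{|y|>5}\big(|\nabla\phi|^2+\phi_1^2\big)\le CQ(w).
\]
\end{Lem}

\begin{proof}
Chiron and Pacherie \cite[Proposition 1.3]{CP}, refining \cite{DFK}, prove this with $n=0$ for $w\in C_c^\infty(\R^2\setminus\{0\})$ under three conditions: $w$ is orthogonal to both derivatives of $W$ on a fixed disc, and $\mathrm{Im}(w/W)$ has mean zero on a fixed annulus. By density it holds for compactly supported $w\in H^1$ satisfying these conditions. For general $w$, choose $n$ so that $w-n$ satisfies them. If $\zeta$ is a cutoff equal to $1$ on a large disc, then $Q(w-\zeta n)=Q(w)+\int|\nabla\zeta|^2|n|^2$. Now let $\zeta\to1$ with $\|\nabla\zeta\|_2\to0$.
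\end{proof}

We now split a function $v=U\psi\in H^1(\Om)$ into planar pieces and a piece without vortices. Let $R_0=\eps^{0.99}$ and $R_0\le R\le\eps^{0.98}$. Put $A_R=\{R\le r\le2R\}$ and $\chi_k=\chi(r_k/R)$. Let $c_k=\int\varrho_k\psi_2$, where $\varrho_k=R^{-2}\varrho(r_k/R)$ is a smooth probability density supported in $A_R$. Define
\[
\tp=\psi-\sum_k\chi_k(\psi-ic_k),\qquad w_k(y)=W(y)\,\big[\chi_k(\psi-ic_k)\big](a_k+\eps y).
\]
Then $v=U\tp+\sum e^{i\vartheta_k}w_k$, and each term has norm $\lea\|v\|$. Put
\[
\fe(\psi,\zeta)=\int\nabla\psi\cdot\nabla\zeta+2\ka\psi_1\zeta_1,\qquad \cE_R(v)=\fe(\tp)+\sum_kQ(w_k).
\]
Here $\fe(\psi)=\fe(\psi,\psi)$, and $\fe(\psi;A)$ will denote the same integral over a set $A$. By Poincar\'e's inequality, $R^{-2}\int|\psi-ic_k|^2\le C\fe(\psi;A_R)$, the integral being over the $k$-th annulus.

We also need the functionals and vectors
\begin{gather*}
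\ell_0(v)=\ip{iU,v},\qquad\ell_j(v)=\eps^{-1}\ip{i\pa_jU,v},\\
n_0=iU,\qquad n_j=\chi(2r_k/r_0)e^{i\vartheta_k}(X_j\cdot\nabla_yW)(y),
\end{gather*}
all of norm $\lea1$. For a family $u$ let $\varpi_u(\xi,\xi')=\ip{i\xi\cdot\pa u,\xi'\cdot\pa u}$. Since $\int_0^\infty ff'=\frac12$,
\begin{equation}\label{sympl}
\varpi_U(\xi,\xi')=\pi\sum_k\Ga_k\,(i\xi_k)\cdot\xi_k'+O(\eps),\qquad \varpi_U(V^H,\cdot)=\pi\,dH+O(\eps).
\end{equation}
The same computation shows that the matrix $(\ell_j(n_l))_{0\le j,l\le2N}$ converges to an invertible matrix, with diagonal blocks $|\Om|$ and $-\lim\varpi_U$.

\begin{Lem}\label{lem:dec}
For an admissible triple and $v=U\psi\in H^1(\Om)$ the following holds.
\begin{itemize}
\item[a)] If $\zeta\in H^1$ equals an imaginary constant on each disc $\{r_k<R_0\}$, then $\ip{Bv,U\zeta}=\fe(\psi,\zeta)+\so\|v\|\|U\zeta\|$.
\item[b)] $\fe(\psi;\{r\ge R_0\})\le C\cE_R(v)+\so\|v\|^2$.
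\item[c)] $\|v\|^2\lea\cE_R(v)+|\ell(v)|^2$.
\item[d)] If $\ell(v)=0$, then $\|v\|^2\lea\ip{Bv,v}$.
\end{itemize}
\end{Lem}

\begin{proof}
a) With $Y=2\nabla\theta-X$ one has the identity
\[
\ip{\cA(U\zeta),v}=\ip{\zeta\cA U,v}+\int\rho^2\big(\nabla\zeta\cdot\nabla\psi+\psi_1Y\cdot\nabla\zeta_2-\psi_2Y\cdot\nabla\zeta_1\big).
\]
The first term is small by Lemma~\ref{lem:first}. The integral extends over $\{r\ge R_0\}$, where $\rho=1+\so$. The field $Y$ is bounded by $C/r$ plus a function in $L^4$. So on this set $\|Y\psi_1\|_2\lea(\eps/R_0+\eps^{1/2})\|v\|$, and similarly for $Y\zeta_1$. Since $Y$ is divergence-free and tangent to $\pa\Om$, the last term can be integrated by parts and is small too. Finally $\eps^{-1}\|(u-U)\cdot v\|_2\lea\eps^\al\|v\|$. Hence the last term of $B$ contributes $2\ka\int\psi_1\zeta_1$ up to the stated error.

b) Apply Lemma~\ref{lem:plane} to $w_k$, and call the resulting vector $b_k$. Then $|b_k|\lea\|v\|$. On $\{r_k\ge R_0\}$ the function $b_k\cdot\nabla W/W$ has energy $\fe$ at most $C|b_k|^2(\eps/R_0)^2$. The claim follows from $\psi=\tp+\sum w_k/W$.

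c) The function $(w_k-b_k\cdot\nabla W)/W$ has energy $\fe\le CQ(w_k)$ on $\{r_k>5\eps\}$, and it is bounded by $C\eps|b_k|$ for $r_k\ge r_0/2$. By Poincar\'e's inequality and \eqref{basic}, its $L^2$ norm on $\{5<|y|<10\}$ is $\lea Q(w_k)^{1/2}+\eps|b_k|$. So the constant $c$ of Lemma~\ref{lem:plane} obeys the same bound, and so does the norm of $\chi(2r_k/r_0)e^{i\vartheta_k}(w_k-b_k\cdot\nabla W)$. Apply Poincar\'e's inequality also to $\tp$. We obtain coefficients $b^j$ with
\[
\Big\|v-\sum_{j=0}^{2N}b^jn_j\Big\|\lea\cE_R(v)^{1/2}+\eps\|v\| .
\]
Applying $\ell$ bounds the $b^j$.

d) Write $v=U\tp+\sum e^{i\vartheta_k}w_k$. On $\{r_k\le2R\}$, the operator $e^{-i\vartheta_k}Be^{i\vartheta_k}$ differs from $\ka L_0$ by first order terms with bounded coefficients, by a potential of $L^2$ norm $\lea1$, and by the replacement of $u$ with $U$ in its last term. By H\"older's inequality on this small disc, $e^{i\vartheta_k}w_k$ contributes $Q(w_k)+\so\|v\|^2$. All other terms are given by a), and the cross terms are integrals over $A_R$. Thus
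\[
|\ip{Bv,v}-\cE_R(v)|\le C\fe(\psi;A_R)+\so\|v\|^2 .
\]
There are at least $c|\log\eps|$ disjoint annuli $A_R$. By b), one of them satisfies
\begin{equation}\label{pigeon}
\fe(\psi;A_R)\le C|\log\eps|^{-1}\cE_R(v)+\so\|v\|^2 .
\end{equation}
Now use c).
\end{proof}

\section{Finite-Dimensional Reduction}\label{sec:red}

\begin{Lem}\label{lem:slow}
For every $m\ge1+\al$ there are families
\[
u=u^0+O(\eps^{1+\al}),\qquad V=V^H+O(\eps^\al),\qquad\mu=\mu^0+O(\eps^\al)
\]
with $\cR(u,V,\mu)=O_*(\eps^m)$ and $\fm(u)=O(\eps^{m+1})$.
\end{Lem}

\begin{proof}
Lemma~\ref{lem:first} is the case $m=1+\al$. To pass from $m$ to $m+\al$ we solve
\begin{equation}\label{lin}
Bv-iV'\cdot\pa U-\mu'U-\nu iU=-\cR,\qquad\ell(v)=0,\qquad2\ip{U,v}=-\fm
\end{equation}
for $v\in H^1$, $V'\in\R^{2N}$ and $\mu',\nu\in\R$. The functional $\eps^{-1}\ip{U,\cdot}$ is bounded, vanishes on all $n_j$, and equals $\int\rho^2$ on $\eps U$. So the normalized constraints have a dual basis of norm $\lea1$. By Lemma~\ref{lem:dec}\,d) and the Lax--Milgram lemma, \eqref{lin} is uniquely solvable, also with a nonzero right-hand side for $\ell(v)$, and
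\[
\|v\|+\eps|V'|+\eps|\mu'|+|\nu|\lea\|\cR\|_*+|\ell(v)|+\eps^{-1}|\fm| .
\]
The solution is smooth in $(a,\eps)$, and smooth inside $\Om$ by elliptic regularity.

By \eqref{basic} and \eqref{words}, the iterated commutators of $B$ with $\cD_j$, $\eps\pa_j$, $\eps\pa_\eps$ are forms of norm $\lea1$. Indeed, those of $\cA$ are bounded on $H^1$. In $\ka(u\cdot v)(u\cdot w)$ the factor $u$ is replaced by a nonempty word $u'$ applied to $u$, and $\eps^{-1}\|u'\cdot v\|_2\lea\|v\|_{H^1}$. Applying words to \eqref{lin} and using induction on their length, we get
\[
v=O(\eps^m),\qquad V'=O(\eps^{m-1}),\qquad\mu'=O(\eps^{m-1}).
\]

Let $u^+=u+v$, $V^+=V+V'$ and $\mu^+=\mu+\mu'$. The new residual is
\begin{align*}
\cR^+=\nu iU&-iV\cdot\cD v-(iV'\cdot\pa+\mu')(u^+-U)\\
&+\ka\big(2(u\cdot v)v+|v|^2u+|v|^2v\big).
\end{align*}
The second term is $O_*(\eps^{m+1})$ by \eqref{basic}. The third is $O_*(\eps^{m+\al})$, because $u^+-U=O_1(\eps^{1+\al})$ and $\pa_j=\cD_j-X_j\cdot\nabla+i\beta_j$. The last is $O_*(\eps^{2m-1})$. Hence $\cR^+=\nu iU+O_*(\eps^{m+\al})$. Moreover
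\[
\fm(u^+)=2\ip{u-U,v}+\|v\|_2^2=O(\eps^{m+1+\al}).
\]
Finally $\ip{\cR^+,iu^+}=-\frac12V^+\cdot\pa\,\fm(u^+)$ and $iu^+=O(1)$. So $\nu=O(\eps^{m+\al})$.
\end{proof}

From now on $m$ is large, and we write $\hat u=u-U$.

\begin{Lem}\label{lem:orbit}
One has $V=V^H+O(\eps^2)$. There are a $(T,\si)$-periodic curve $a=z+O(\eps^2)$ and a number $\la=O(\eps^{m-1})$ with $\dot a=V(a)+\la\nabla H(a)$. The last two bounds hold for all derivatives $\pa_t$, $\eps\pa_\eps$.
\end{Lem}

\begin{proof}
Let $E(u)=\int\frac12|\nabla u|^2+\frac\ka4(1-|u|^2)^2$. For any triple,
\begin{equation}\label{ham}
\ip{\cR,\xi\cdot\pa u}=-\varpi_u(V,\xi)+\xi\cdot\pa E(u)-\tfrac12\mu\,\xi\cdot\pa\,\fm(u).
\end{equation}
For $(U,V^H,0)$ and a coordinate vector $\xi$, the left-hand side is, by \eqref{RU},
\[
\int P\rho\,\pa_j\rho+\rho\,\pa_j\theta\,(V_k^H-2\nabla\vartheta_k)\cdot\nabla\rho .
\]
Expand the smooth factors around $a_k$. The leading terms are odd in $x-a_k$, and the rest is bounded by $Cr|\nabla\rho|$. So the integral is $O(\eps^2)$.

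Next, $E'(U)=\cR(U,V^H,0)+iV^H\cdot\pa U=O_*(\eps)$, while $\hat u$ is $O(\eps)$ and $O_1(\eps^{1+\al})$. Hence $E(u)-E(U)=O(\eps^2)$. The entries of $\varpi_u-\varpi_U$ are
\[
\pa_j\ip{i\pa_lU,\hat u}-\pa_l\ip{i\pa_jU,\hat u}+\ip{i\pa_l\hat u,\pa_j\hat u}=O(\eps^2).
\]
Subtracting the two instances of \eqref{ham} and using \eqref{sympl}, we get $V=V^H+O(\eps^2)$.

On $(T,\si)$-periodic curves, $\xi\mapsto\dot\xi-DV^H(z)\xi$ is Fredholm of index $0$ with kernel $\R\dot z$. Its cokernel is therefore spanned by $\nabla H(z)$, which solves the adjoint equation. The implicit function theorem gives $a$ and $\la$, normalized by $\int_0^T(a-z)\cdot\dot z=0$. Since $E(u(a(t)))$ is $T$-periodic,
\[
\int_0^TV\cdot\pa E(u)\,dt+\la\int_0^T\nabla H\cdot\pa E(u)\,dt=0 .
\]
By \eqref{ham} and \eqref{sympl}, the first integral is $O(\eps^{m-1})$ and the second tends to $\pi\int|\nabla H(z)|^2>0$.
\end{proof}

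We replace $u$ by $u-(1-\De)^{-1}\cR$. This changes $u$ by $\lea\eps^{m-1}$ in $H^1$, and the new residual is $\lea\eps^{m-3}$ in $L^2$. As $m$ is arbitrary, we rename it. With \eqref{heat} we then have the following bounds, which persist under any number of derivatives $\eps\pa_j$, $\eps\pa_\eps$:
\begin{equation}\label{man}
\|u-u^0\|+\|\hat u\|_{H^1}+\|\hat u\|_\infty\lea\eps^{1+\al},\quad\|\De u\|_2\lea\ka,\quad\|\cR\|_2+|\fm|+|\la|\lea\eps^{m+1}.
\end{equation}
Let $\bar\mu(\ka)$ be the mean of $\mu(a(t))$, and put
\begin{gather*}
\Theta(t)=\int_0^t(\mu(a)-\bar\mu),\qquad u_*(t)=e^{-i\Theta(t)}u(a(t)),\\
F(v)=-i\pa_tv-\De v+\ka(|v|^2-1)v-\bar\mu v .
\end{gather*}
The constant $\bar\mu$ will be removed by scaling at the end. It is bounded, and $\ka\pa_\ka\bar\mu$, $\ka\pa_\ka\Theta$ and $\ka\pa_\ka\dot\Theta$ are $\lea\eps^\al$. The function $u_*$ is $T$-periodic. The following bounds hold uniformly in $t$ and persist under derivatives $\ka\pa_\ka$:
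\begin{equation}\label{ustar}
\begin{gathered}
\|\pa_t^nu_*\|_\infty\lea\eps^{-n},\qquad\|\pa_tu_*\|_3\lea\eps^{-1/3},\\
\|\De\pa_t^nu_*\|_2\lea\eps^{-n-2},\qquad\|\pa_t^nF(u_*)\|_2\lea\eps^{m-n}.
\end{gathered}
\end{equation}

\section{Monotonicity of the Small Eigenvalues}\label{sec:mon}

In this section and in Section~\ref{sec:proof}, $\iip{\cdot,\cdot}$ and $\|\cdot\|_2$ refer to the real Hilbert space $L^2(\R/T\Z\times\Om)$. Let $\om=2\pi/T$, and let $\Pi_J$ be the projection onto the modes $e^{-il\om t}$ with $|l|\le J$. The linearization of $F$ at $u_*$ is
\[
L=-i\pa_t-\De+\cV,\qquad\cV v=\big(\ka(|u_*|^2-1)-\bar\mu\big)v+2\ka(u_*\cdot v)u_* .
\]
It almost annihilates $g_1=iu_*$ and $g_2=\pa_tu_*$. To remove these two directions put
\begin{gather*}
Z_0=u_*+2\ka\pa_\ka u_*,\qquad Z_j=e^{-i\Theta}\pa_ju(a),\qquad y_1=iZ_0,\qquad y_2=i\sum_j\pa_jH(a)Z_j,\\
\wt Lv=Lv+\iip{v,y_1}y_1+\iip{v,y_2}y_2 .
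\end{gather*}
All these functions have norm $\|\cdot\|_2\lea1$. We have $\iip{y_1,g_1}\to T|\Om|$. By \eqref{sympl}, $\iip{y_2,g_2}\to-\pi\int|\nabla H(z)|^2$. The bound on $\fm$ gives $|\iip{y_2,g_1}|\lea\eps^m$. Hence
\begin{equation}\label{trans}
\text{the matrix $(\iip{y_i,g_j})$ has an inverse of norm $\lea1$.}
\end{equation}

\begin{Prop}\label{prop:mon}
Let $m\ge100$ and $J\ge\eps^{-40}$. If $v=\Pi_Jv$ takes values in $D(\De)$ and $\|\Pi_J\wt Lv\|_2\le\eps^{30}\|v\|_2$, then
\[
\iip{(\pa_\ka\wt L)v,v}\ge2\eps^3\|v\|_2^2 .
\]
\end{Prop}

\begin{proof}
Let $\|v\|_2=1$, $\cG=\ka\pa_\ka\cV$ and $D=i\pa_t$. Quantities attached to a single vortex are periodic with a multiple of $T$; their time integrals are averaged accordingly.

\step1{Orthogonality conditions}
Let $v'=\chi(\eps^{35}|D|)v$. The commutator of this cutoff with $\cV$ has norm $\lea\eps^{32}$, and the cutoff changes the $y_i$ by less than any power of $\eps$. So $\|\wt Lv'\|_2\lea\eps^{30}$. Pairing with $g_j$ and using \eqref{trans}, we get
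\begin{equation}\label{small}
|\iip{v,y_i}|+|\iip{v',y_i}|+\|Lv'\|_2\lea\eps^{30}.
\end{equation}
It therefore suffices to prove $\iip{\cG v,v}\ge3\eps$.

For any $Z$ one has $\frac d{dt}\ip{iv',Z}=\ip{v',LZ}-\ip{Lv',Z}$. Differentiating $F(u_*)$ in $\ka$ and $\cR$ in $a$, we find, up to errors $\lea\eps^{m-1}$,
\[
L(iu_*)=0,\qquad LZ_0=2\ka(1+\pa_\ka\bar\mu)u_*,\qquad LZ_j=i\sum_l\pa_jV^lZ_l+\pa_j\mu\,u_* .
\]
By the first identity, $\ip{v',u_*}$ is constant up to $\lea\eps^{30}$. By the second identity and periodicity, this constant is $\lea\eps^{30}$. Then $\ip{iv',Z_0}$ is constant up to $\lea\eps^{28}$, and its mean is small by \eqref{small}.

By the third identity, the vector $(\ip{iv',Z_j})_{j\ge1}$ solves the adjoint linearized equation of $V$ along $a$, up to $\lea\eps^{30}$. By \eqref{small} it is almost orthogonal to $\nabla H(a)$. Nondegeneracy shows that it is $\lea\eps^{30}$. Now compare $Z_j$ with $e^{-i\Theta}\pa_jU$, and $Z_0$ with $e^{-i\Theta}U$, by means of \eqref{man}. This gives
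\begin{equation}\label{orth}
\|\ell(e^{i\Theta}v')\|_{L^2(dt)}\lea\eps^\al .
\end{equation}

\step2{Splitting in time frequency}
Let $\La=K\ka$, where the large constant $K$ is fixed in Step 3. Constants $C$ do not depend on $K$. Take smooth even real functions with $\phi_{\rm lo}^2+\phi_{\rm hi}^2=1$, such that $\phi_{\rm lo}=1$ on $[-1,1]$ and $\phi_{\rm lo}=0$ outside $[-2,2]$. Put $v_\bullet=\phi_\bullet(D/\La)v$ and
\[
S^2=\int\|e^{i\Theta}v_{\rm lo}\|^2dt+\ka\|v_{\rm hi}\|_2^2\ \ge1 .
\]
Let $\Pi'$ be the projection onto $\La/2\le|D|\le3\La$.

Let $A(t)$ be one of $\cV$, $\cG$ and $\ell(e^{i\Theta}\cdot)$. Each time derivative of $A$ costs a factor $\eps^{-1}$, so its frequencies beyond $\eps^{-3/2}$ are negligible. Writing $\phi_\bullet(D/\La)$ as a convolution, we get
\begin{equation}\label{comm}
\|[A,\phi_\bullet(D/\La)]v\|\le C\La^{-1}\sup_t\|\pa_tA\|\,\|\Pi'v\|_2+C\eps^{30},
\end{equation}
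for any of the spatial operator norms used below.

A first application gives $\|Lv_{\rm lo}\|_2\lea\eps^{-1}S$. Hence $\pa_tv_{\rm lo}$ is $\lea\eps^{-1}S$ in $L^2_t(H^1)^*$, and $\Pi'v_{\rm lo}$ is $\lea\eps S$ in that space. Interpolation with $L^2_tH^1$ yields $\|\Pi'v\|_2\lea\eps^{1/2}S$. Insert this into \eqref{comm} and use \eqref{ustar}. The commutators with $\cV$ and $\cG$ are then $\lea\eps^{-1/2}S$ in $L^2$, and $\lea\eps^{1/6}S$ in $L^2_tL^{6/5}$. The commutator with $\ell$ is $\lea\eps^{1/2}S$. Together with \eqref{orth} this gives
\begin{gather}
\|Lv_{\rm lo}\|_2\lea\eps^{-1/2}S,\qquad\|Lv_{\rm lo}\|_{L^2_tL^{6/5}}+\|\ell(e^{i\Theta}v_{\rm lo})\|_{L^2(dt)}\le\so S,\label{lo}\\
\iip{\cG v,v}=\iip{\cG v_{\rm lo},v_{\rm lo}}+\iip{\cG v_{\rm hi},v_{\rm hi}}+\so S^2.\label{split}
\end{gather}
Moreover $(i\pa_t+\De)v_{\rm hi}=\phi_{\rm hi}(D/\La)\Pi_J(\cV v-Lv)$, so that
\begin{equation}\label{hi}
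\|(i\pa_t+\De)v_{\rm hi}\|_2\le C\ka s,\qquad s:=\|v_{\rm hi}\|_2+\eps^{5/4}S .
\end{equation}

\step3{High frequencies}
Both $\big|1-|u_*|^2\big|$ and $|\ka\pa_\ka u_*|$ are at most $C(1+r/\eps)^{-2}+\so$. Hence, pointwise,
\[
\ka^{-1}\cG w\cdot w\ge\big(1-C(1+r/\eps)^{-2}-\so\big)|w|^2+\mathrm{Re}(\bar u_*^2w^2).
\]
By \eqref{hi}, the modes $l<0$ of $v_{\rm hi}$ have norm at most $Cs/K$. The square of the remaining part has frequencies at least $2\La$, where $u_*^2$ is negligible. So for $w=v_{\rm hi}$ the integral of the last term is at most $Cs^2/K$ in absolute value.

We claim the local smoothing estimate
\begin{equation}\label{smooth}
\iint_{r\le A\eps}|v_{\rm hi}|^2\le CAK^{-1/4}s^2\qquad\text{for fixed }A\ge1 .
\end{equation}
Let $w$ be $v_{\rm hi}$ times a fixed cutoff in $C_c^\infty(\Om)$ that equals $1$ near the paths of the vortices. On the plane, \eqref{hi} gives
\[
\|(\La-\De)^{-1/2}(i\pa_t+\De)w\|_2\le C\eps^{-1}K^{-1/2}s .
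\]
So the spatial frequencies $|\xi|^2\le\La/2$ of $w$ have norm at most $Cs/K$. Let $w'$ be the rest, translated by $-a_k(t)$. The translation adds a first order term with bounded coefficients, so $\||\nabla|^{-1}(i\pa_t+\De)w'\|_2\le C\eps^{-1}K^{-1/2}s$.

Put $b=\eps^{-1}K^{-1/4}$. The part of $w'$ on which the symbol of $i\pa_t+\De$ exceeds $b|\xi|$ in modulus has norm at most $CK^{-1/4}s$. For each time frequency, the other part has its Fourier support in an annulus of width $2b$. Cut the annulus into two pieces, each of which meets the lines parallel to one axis in length at most $Cb$. The Cauchy--Schwarz inequality along these lines shows that a disc of radius $A\eps$ carries at most the fraction $CA\eps b$ of the squared norm. This proves \eqref{smooth}.

Choosing first $A$ and then $K$ large, we obtain
\begin{equation}\label{Ghi}
\iip{\cG v_{\rm hi},v_{\rm hi}}\ge\tfrac12\ka\|v_{\rm hi}\|_2^2-\so S^2 .
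\end{equation}

\step4{Low frequencies away from the cores}
In Steps 4 to 6 we write $v=U\psi$ for $e^{i\Theta}v_{\rm lo}$. We use the admissible triple $(u,\dot a,\mu)$ and write $\dot\psi=(\pa_t+X\cdot\nabla)\psi$. This derivative annihilates $\rho$, $\chi_k$ and $\varrho_k$. Since $\cD_jU=0$, we have $e^{i\Theta}Lv_{\rm lo}=-iU\dot\psi+Bv$. For $\zeta(t)$ as in Lemma~\ref{lem:dec}\,a), estimate \eqref{lo} therefore gives
\begin{equation}\label{outer}
\iint\rho^2(\dot\psi_2\zeta_1-\dot\psi_1\zeta_2)+\int\fe(\psi,\zeta)\,dt=\so S\Big(\int\|U\zeta\|^2dt\Big)^{1/2}.
\end{equation}

Choose $R$, independent of $t$, so that \eqref{pigeon} holds after integration in time. Put $\cE=\int\cE_R(v)\,dt$ and $\eta^2=\int\fe(\psi;A_R)\,dt+\eps^cS^2$, with $c>0$ so small that all errors $\so$ below are absorbed. Then
\[
\eta^2\le C|\log\eps|^{-1}\cE+\so S^2 .
\]
We write $\approx$ for equality up to $C(\eta\cE^{1/2}+\eta^2)$.

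Taking $\zeta=\dot c_k\varrho_k/\rho^2$ in \eqref{outer} gives
\begin{equation}\label{cdot}
\|\dot c_k\|_{L^2(dt)}\le\frac{C\eta}{\eps R}.
\end{equation}
By Lemma~\ref{lem:plane}, $\int|W\cdot w_k|\,dy\le C(R/\eps)Q(w_k)^{1/2}+C|b_k|$. Hence
\begin{equation}\label{cm}
\eps^2\iint|\dot c_k|\,|W\cdot w_k|\,dy\,dt\approx0 .
\end{equation}

Next take $\zeta=\tp_1-i\tp_2$. Up to a total derivative, the first integrand in \eqref{outer} is $\sum c_k\chi_k\rho^2\dot\psi_1$. Its integral equals $-\eps^2\sum\iint\dot c_kW\cdot w_k\approx0$. We obtain the equipartition relation
\begin{equation}\label{equi}
\|\nabla\tp_2\|_2^2\approx\|\nabla\tp_1\|_2^2+2\ka\|\tp_1\|_2^2 .
\end{equation}

Finally, for an arbitrary real $\zeta$, test \eqref{outer} with $(1-\sum\chi_k)\zeta/\rho^2$. By \eqref{cdot},
\begin{equation}\label{real}
\Big|\iint\zeta\,\pa_t\tp_2+\int\fe(\tp_1,\zeta)\,dt\Big|\le C\eta\Big(\int\fe(\zeta)\,dt\Big)^{1/2}.
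\end{equation}
The map $v_{\rm lo}(t)\mapsto\tp(t)$ has norm $\lea1$ on $H^1$, and its time derivative has norm $\lea\eps^{-1}$. On $v_{\rm lo}$ the operator $\pa_t$ agrees with $\pa_t\phi_{\rm lo}(D/2\La)$, which has norm at most $4\La$. Commuting, we get
\[
\|\pa_t\nabla\tp_2\|_2\le4\La\|\nabla\tp_2\|_2+\La\so S .
\]
Let $\zeta$ in \eqref{real} be the spectral projection of $\tp_1$ onto $\{-\De>8\La\}$. It follows that $\|\nabla\zeta\|_2\le\frac12\|\nabla\tp_2\|_2+C\eta$. Thus
\[
\|\nabla\tp_1\|_2^2\le8\La\|\tp_1\|_2^2+\tfrac12\|\nabla\tp_2\|_2^2+C\eta^2 .
\]
Together with \eqref{equi} this yields
\begin{equation}\label{out}
\int\fe(\tp)\,dt\le CK\ka\|\tp_1\|_2^2+C(\eta\cE^{1/2}+\eta^2).
\end{equation}

\step5{Low frequencies in the cores}
Let $\cG_0=\cV_0+\frac12y\cdot\nabla\cV_0$. Explicitly, with $f=f(|y|)$,
\[
\cG_0w\cdot w=\big(f^2-1+|y|ff'\big)|w|^2+2\big(1+|y|f'/f\big)(W\cdot w)^2 .
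\]
The first coefficient is negative at the origin and decays like $|y|^{-4}$.

Put $v_k(t,y)=(e^{-i\vartheta_k}v)(t,a_k+\eps y)$. By \eqref{lo} and \eqref{man}, the function $F_k=-i\eps^2\pa_tv_k+L_0v_k$ has $L^2(dt\,dy)$ norm at most $\eps^{1/3}S$ on $\{|y|\le2R/\eps\}$. Since $w_k=\chi_k(v_k-ic_kW)$,
\begin{equation}\label{inner}
-i\eps^2\pa_tw_k+L_0w_k=\chi_kF_k-\eps^2\dot c_k\chi_kW-[\De_y,\chi_k]\big(W(\psi-ic_k)\big).
\end{equation}
Pair this with $(y\cdot\nabla+1)w_k$ and integrate in time. The operator $y\cdot\nabla+1$ is antisymmetric, so the time derivative drops out. The left-hand side becomes $\int Q(w_k)\,dt-\iint\cG_0w_k\cdot w_k$.

On the right, the first term is $\lea\eps^{1/3}(R/\eps)S^2$. In the second term move $y\cdot\nabla+1$ onto $\chi_kW$. This produces a bounded real multiple of $W$, and \eqref{cm} applies. The third term contains only radial derivatives, and is at most $C\int\fe(\psi;A_R)\,dt$. Thus
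\begin{equation}\label{virial}
\iint\cG_0w_k\cdot w_k\approx\int Q(w_k)\,dt .
\end{equation}

It remains to treat the phase $c_k$. Let $Z=iy\cdot\nabla W$, which decays like $|y|^{-2}$. Applying $y\cdot\nabla$ to $L_0(iW)=0$ gives $L_0Z=-2\cG_0(iW)$. Hence $\int\cG_0(iW)\cdot iW=0$. Now pair \eqref{inner} with $c_kZ$, using $|c_k|\lea\|v\|$ and $Z\cdot W=0$. The right-hand side contributes $\so S^2$, because of the decay of $Z$. The time derivative contributes $\eps^2\iint\dot c_kZ\cdot iw_k$, which is $\lea(\eps/R)S^2$ by \eqref{cdot}. Therefore $\iint c_k\cG_0(iW)\cdot w_k=\so S^2$, and \eqref{virial} becomes
\begin{equation}\label{core}
\iint\cG_0(w_k+ic_kW)\cdot(w_k+ic_kW)\approx\int Q(w_k)\,dt .
\end{equation}

\step6{Conclusion}
We first check that
\begin{equation}\label{GU}
\iip{\cG v_{\rm lo},v_{\rm lo}}=\iint\ka\pa_\ka\big[\ka(\rho^2-1)|v|^2+2\ka(U\cdot v)^2\big]+\so S^2 ,
\end{equation}
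where $a$ and $v$ are held fixed in the derivative. The variation of $a$ contributes $\so S^2$, because $|\ka\pa_\ka a|\lea\eps^2$ and $|\pa_jU|\le C/(r+\eps)$. The variation of $\bar\mu$ is also negligible. So are the terms containing $\hat u$. Indeed, \eqref{man} applies, and
\[
\ka(|u|^2-\rho^2)=\rho^2(\mu^0-p)+\text{a remainder of size $\lea\eps^\al$ in $L^2(\Om)$},
\]
so the derivative $\ka\pa_\ka$ of this function is $\lea\eps^\al$ in $L^2(\Om)$. With $\Theta_1=\ka\pa_\ka\Theta$, the variation of the phase contributes
\[
-4\ka\iint\Theta_1(u\cdot v)(iu\cdot v)=2\iip{Lv_{\rm lo},i\Theta_1v_{\rm lo}}-\iint\dot\Theta_1|v|^2=\so S^2
\]
by \eqref{lo}. This proves \eqref{GU}.

For $r_k\le R$ the integrand in \eqref{GU} is $\ka\cG_0(w_k+ic_kW)\cdot(w_k+ic_kW)$. For $r\ge R$ it is $2\ka\psi_1^2(1+\so)$, up to an error bounded by $C\eps^2r^{-4}|v|^2$. By \eqref{core},
\[
\iip{\cG v_{\rm lo},v_{\rm lo}}\approx\sum_k\int Q(w_k)\,dt+2\ka\|\tp_1\|_2^2 .
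\]
By \eqref{out} this gives $\iip{\cG v_{\rm lo},v_{\rm lo}}\ge\cE/(CK)-\so S^2$. Lemma~\ref{lem:dec}\,c) and \eqref{lo} give $\int\|v\|^2dt\lea\cE+\so S^2$. Adding \eqref{Ghi} and using \eqref{split}, we find for the original function $v$ that $S^2\lea\iip{\cG v,v}$. Since $S\ge1$, the proof is complete.
\end{proof}

\section{Spectral Barriers}\label{sec:bar}

This section concerns only the polygon, and the letter $a$ now denotes a function on $\Om$.

\begin{Prop}\label{prop:bar}
Let $\Om$ be a rational polygon and $\om>0$. There are $\ga\in(0,10^{-3})$ and $C$ such that every interval $[E,2E]$ with $E$ large contains an integer $J$ with the following properties.
\begin{itemize}
\item[a)] At most $CJ^{3\ga}$ eigenvalues satisfy $|\la_j-\om J|\le J^{3\ga}$.
\item[b)] Let $P_J$ be the spectral projection of $-\De$ onto $\{|\la-\om J|\le J^{10\ga}\}$. Then $\|P_JaP_J\|\le J^{-10\ga}\|a\|_{C^{1/4}}$ for every $a$ of mean zero.
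\end{itemize}
\end{Prop}

We begin with the billiard flow. Athreya and Forni \cite{AF} proved a polynomial rate of equidistribution in almost every direction. We need it in the mean over directions. As in their work, the input is the recurrence theorem of \cite{At}.

\begin{Lem}\label{lem:class}
Let $x(s)$ be the unit speed billiard path with initial data in $\Om\times S^1$. There is $c\in(0,1)$ such that, for all $L>0$ and all $a\in C^1(\overline\Om)$ of mean zero,
\[
\int_{\Om\times S^1}\Big|\frac1L\int_0^La(x(s))\,ds\Big|^2\le CL^{-c}\|a\|_{C^1}^2 .
\]
\end{Lem}

\begin{proof}
Unfold $\Om$ to a compact translation surface $\Sigma$, scaled to have area one. Then $a$ lifts to a Lipschitz function of mean zero, which we normalize to have norm one. If $\Sigma$ is a torus, the claim follows from Fourier series.

Let the genus be at least two; see \cite{Yo} for the standard facts used here. Rotate $\Sigma$ so that the given direction is vertical. Let $\Sigma_n$ be its image under $\mathrm{diag}(2^n,2^{-n})$. We use two theorems.
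\begin{itemize}
\item By \cite[Theorem 1.1(3)]{At}, there are a compact subset $\mathcal Y$ of the stratum and $c_1>0$ with the following property. For large $n_1$, and outside a set of directions of measure $e^{-c_1n_1}$, at most $n_1/5$ of the surfaces $\Sigma_n$ with $n<2n_1$ lie outside $\mathcal Y$. (The theorem is stated in continuous time; enlarge the compact set to pass to integer $n$.)
\item By \cite{Ma}, if the forward orbit of a surface returns to $\mathcal Y$ infinitely often, then its vertical flow is uniquely ergodic. Such a surface has no vertical saddle connection.
\end{itemize}
Put $m_n=2^{-n}\sup|\int_\ga a|$, the supremum being over nonsingular vertical segments $\ga\subset\Sigma_0$ of length at most $2^n$. This sequence is nonincreasing, and $m_0\le1$. Call $n$ \emph{$p$-good} if, for each $1\le j\le p$, at least half of $\Sigma_n,\dots,\Sigma_{n+j-1}$ lie in $\mathcal Y$. We claim that there is $p$, independent of $a$ and of the direction, such that
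\begin{equation}\label{contr}
m_{n+p}\le\tfrac12m_n+p2^{-n}\qquad\text{for all $p$-good }n .
\end{equation}

Suppose that there is a counterexample for each $p$. A subsequence of the corresponding surfaces $\Sigma_n$ converges to some $\Sigma_\infty$, whose orbit returns to $\mathcal Y$ infinitely often. View $a'=a/m_n$ as a function on $\Sigma_n$. Its integrals over vertical segments of length at most $1$ are bounded by $1$. Its horizontal Lipschitz constant is at most $2^{-n}/m_n\le1/p$.

Represent $\Sigma_\infty$ by rectangles over an interval exchange without connections. For large $p$, the surface $\Sigma_n$ has a representation with the same permutation, and with nearby widths $l_i$ and heights. The integral of $a'$ along a vertical crossing of the $i$-th rectangle is $s_i+O(1/p)$, with bounded numbers $s_i$. Since $a'$ has mean zero, $\sum l_is_i=O(1/p)$.

By unique ergodicity, in all itineraries of a large fixed length on $\Sigma_\infty$ the frequencies of the rectangles are as close as we wish to their relative widths. Nearby interval exchanges have the same itineraries of that length. Hence $|\int_\ga a'|\le|\ga|/4+C'$ for all vertical segments in $\Sigma_n$, with $C'$ independent of $p$. This gives $m_{n+p}\le(\frac14+C'2^{-p})m_n$, a contradiction. So \eqref{contr} holds.

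Now take a direction outside the exceptional set. The $n\in[n_1,2n_1-p]$ that are not $p$-good are covered by disjoint intervals, in each of which more than half of the surfaces lie outside $\mathcal Y$. So there are at most $2n_1/5$ of them. For large $n_1$ we can therefore apply \eqref{contr} at least $n_1/2p$ times in succession. This gives $m_{2n_1}\le2^{-n_1/2p}+2p2^{-n_1}$, and the lemma follows.
\end{proof}

The next argument follows the usual proof of quantum ergodicity \cite{ZZ,MR}. Because the sides are straight, wave packets can be followed for polynomially long times.

\begin{Lem}\label{lem:qe}
There is $\de_0\in(0,\frac1{16}]$ such that, for $E\ge1$ and $a\in C^1(\overline\Om)$ of mean zero,
\[
\sum_{\la_j\le E,\ |\la_j-\la_l|\le E^{1/4}}\Big|\int_\Om a\varphi_j\overline{\varphi_l}\Big|^2\le CE^{1-\de_0}\|a\|_{C^1}^2 .
\]
\end{Lem}

\begin{proof}
Let $\|a\|_{C^1}=1$ and let $E$ be large. Put $\tau=E^{-7/16}$ and $b=E^{-1/8}$. Let $P$ be the spectral projection onto $[0,E]$, and let $A=\tau^{-1}\int_0^\tau e^{-it\De}ae^{it\De}dt$. The sum is at most $C\|AP\|_{HS}^2$.

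Fix a real function $\zeta\in C_c^\infty(B_1)$ of $L^2$ norm one. Put $\zeta_x(x')=b^{-1}\zeta((x'-x)/b)$ and $g_{x,\xi}(x')=\zeta_x(x')e^{i\xi\cdot x'}$. Define
\[
\Xi=(2\pi)^{-2}\int_{\mathrm{dist}(x,\C\setminus\Om)>b}\int_{|\xi|\le2\sqrt E}g_{x,\xi}\otimes\overline{g_{x,\xi}}\,d\xi\,dx .
\]
Without the restriction on $\xi$, this would be multiplication by a function with values in $[0,1]$ that equals $1$ at distance more than $2b$ from $\pa\Om$. In particular $0\le\Xi\le1$. The boundary strip contributes at most $CbE$ to $\mathrm{tr}\,P(1-\Xi)$. For $\la_j\le E$ we have $\int\|(\De+\la_j)(\zeta_x\varphi_j)\|_2^2\,dx\le Cb^{-2}E$. So the frequencies $|\xi|>2\sqrt E$ contribute at most $Cb^{-2}E^{-1}$ for each $j$. Hence
\[
\|AP\|_{HS}^2\le2\,\mathrm{tr}(A\Xi A^*)+2\,\mathrm{tr}\,P(1-\Xi)\le C\iint\|Ag_{x,\xi}\|_2^2\,d\xi\,dx+CE^{7/8}.
\]

Let $x(t)$, $0\le t\le\tau$, be the billiard path from $x$ with velocity $2\xi$. Its length is at most $4E^{1/16}$. Since the flow preserves measure, the paths that come within $C_0b$ of a vertex form a fraction at most $CE^{-1/16}$ of all paths.

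Consider any other path. The packet $\zeta_{x+2t\xi}(x')e^{i\xi\cdot x'-it|\xi|^2}$ solves the free Schr\"odinger equation up to an error $Cb^{-2}$ in $L^2$. If $C_0$ is large, its support meets at most one side of the unfolded polygons at a time. Fold it back into $\Om$, adding the two mirror images when it meets a side. The result lies in $D(\De)$, is supported within distance $b$ of $x(t)$, and satisfies the same error bound. By Duhamel's formula it differs from $e^{it\De}g_{x,\xi}$ by at most $C\tau b^{-2}$. Therefore
\[
\|Ag_{x,\xi}\|_2\le\Big|\frac1\tau\int_0^\tau a(x(t))\,dt\Big|+C(b+\tau b^{-2}).
\]
Now integrate, and apply Lemma~\ref{lem:class} with $L=2|\xi|\tau$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:bar}]
Let $\de=\de_0/24$ and $\ga=\de/10$. There are at most $CE$ eigenvalues below $3\om E$. So a) holds for two thirds of the integers in $[E,2E]$ if $C$ is large.

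Embed $\overline\Om$ in a square torus. Let $e_k$ be the exponentials on this torus, restricted to $\Om$, with their means subtracted. A pair of eigenvalues belongs to at most $CE^\de$ of the windows. By Lemma~\ref{lem:qe},
\[
\sum_{E\le J\le2E}\ \sum_{|k|\le E^{5\de}}\|P_Je_kP_J\|_{HS}^2\le CE^{1-\de_0+21\de}=CE^{1-3\de}.
\]
So the inner sum is at most $CE^{-3\de}$ for two thirds of the integers $J$.

Let $a$ have mean zero and $\|a\|_{C^{1/4}}\le1$. By Jackson's theorem, $a$ differs uniformly by at most $CE^{-5\de/4}$ from a combination of these $e_k$ whose coefficients are bounded in $\ell^2$. Hence $\|P_JaP_J\|\le CE^{-5\de/4}\le J^{-\de}$ for those $J$. Some $J$ has both properties.
\end{proof}

\section{Proof of Theorem \ref{thm}}\label{sec:proof}

Let $M=20/\ga$ and $m=3M^2$. Choose integers $J_n\in[4^n\eps^{-M},2\cdot4^n\eps^{-M}]$ as in Proposition~\ref{prop:bar}. Then $J_n^\ga\ge\eps^{-20}$ and $2\le J_{n+1}/J_n\le8$. We let $\ka$ vary in an interval $I$ of length one, and use the $J_n$ that belong to its right endpoint. Put $|v|_\De=\|(1-\De)v\|_2$, so that $\|\Pi_Jv\|_\infty\le CJ^{1/2}|v|_\De$, and
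\[
\wt F(v)=F(v)+\iip{v-u_*,y_1}y_1+\iip{v-u_*,y_2}y_2 .
\]

We construct functions $u_n=\Pi_{J_0}u_*+v_1+\dots+v_n$, smooth in $\ka\in I$, and closed sets $I=\cC_0\supset\cC_1\supset\cdots$ with the following properties.
\begin{itemize}
\item[(i)] For $n\ge1$ one has $v_n=\Pi_{J_n}v_n$, $|v_n|_\De\le J_n^{-M}$ and $|\pa_\ka v_n|_\De\le J_n^{-1}$ on $I$.
\item[(ii)] On the $\frac12J_n^{-6}$-neighborhood of $\cC_n$ in $I$ one has $\|F(u_n)\|_2+\|\wt F(u_n)\|_2\le J_n^{-M-6}$ and $|\pa_\ka^2u_n|_\De\le J_n^{30}$.
\item[(iii)] For $n\ge1$ the measure of $\cC_{n-1}\setminus\cC_n$ is at most $CJ_n^{-\ga}$.
\end{itemize}
For $n=0$, (ii) follows from \eqref{ustar}. Suppose that $u_{n-1}$ has been constructed. Write $J=J_n$ and $K=\lfloor J^\ga\rfloor$.

\step1{Removing parameters}
Let $A(\ka)=\Pi_JD\wt F(u_{n-1})\Pi_J$. This operator is self-adjoint and bounded below, and has compact resolvent. By (i), it differs from $\Pi_J\wt L\Pi_J$ by less than $\eps^{50}$, and the same holds for its derivative in $\ka$.

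Its ordered eigenvalues are Lipschitz in $\ka$. Almost everywhere, their derivatives are values of the form $\pa_\ka A$ on corresponding unit eigenvectors. By Proposition~\ref{prop:mon}, an eigenvalue has derivative at least $\eps^3$ while it lies in $[-\eps^{31},\eps^{31}]$. It therefore passes through $[-J^{-4},J^{-4}]$ at most once. Only the lowest $CJ^2$ eigenvalues can do so. Hence
\begin{equation}\label{weg}
\|A(\ka)^{-1}\|\le J^4
\end{equation}
outside a set of measure $C\eps^{-3}J^{-2}$.

Let $\bar a(\ka)$ be the space-time mean of $\ka(2|u_{n-1}|^2-1)-\bar\mu$. Then $\pa_\ka\bar a=1+\so$. By Proposition~\ref{prop:bar}\,a), the condition
\begin{equation}\label{mel}
|\la_j-\om l+\bar a|\ge J^{-4\ga}\qquad\text{for all $j$ and all }J-2K^2\le l\le J
\end{equation}
holds outside a set of measure $CJ^{-\ga}$. Let $\cC_n$ consist of the $\ka\in\cC_{n-1}$ that satisfy \eqref{weg} and \eqref{mel}. Then (iii) holds.

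\step2{The truncated equation}
On the $J^{-6}$-neighborhood $\mathcal O$ of $\cC_n$ in $I$, both conditions persist up to a factor $2$, and (ii) holds for $u_{n-1}$. There $|A^{-1}w|_\De\le CJ^5\|w\|_2$. The nonlinear remainder of $\wt F$ at $u_{n-1}$ is at most $J|v|_\De^2$ for $|v|_\De\le J^{-1}$, with the corresponding Lipschitz bound. The contraction principle gives $v=\Pi_Jv$, smooth in $\ka\in\mathcal O$, such that $u=u_{n-1}+v$ satisfies
\[
\Pi_J\wt F(u)=0,\qquad|v|_\De\le CJ^5\|\wt F(u_{n-1})\|_2\le J^{-M}.
\]
Differentiating the equation twice gives $|\pa_\ka^2u|_\De\le J^{30}$. Interpolation on the components of $\mathcal O$ yields $|\pa_\ka v|_\De\le C(J^{6-M}+J^{15-M/2})$.

Let $v_n$ be $v$ times a cutoff in $\ka$ that is supported in $\mathcal O$, equals $1$ on the $\frac12J^{-6}$-neighborhood of $\cC_n$, and has derivative at most $CJ^6$. Then (i) holds.

The identities $\iip{F(u),iu}=\iip{F(u),\pa_tu}=0$ hold for every $u$. Pair the truncated equation with $iu$ and $\pa_tu$, and use \eqref{trans}. This shows that $\iip{u-u_*,y_i}=0$. So $\wt F(u)=F(u)$ and $\Pi_JF(u)=0$.

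\step3{Decay inside the barrier}
Let $\|\cdot\|_{\mathcal B}$ be the sum of the $C^{1/4}$ norms of the Fourier coefficients in time. This is an algebra norm. By \eqref{ustar} and (i),
\begin{equation}\label{tail}
\|u\|_{\mathcal B}\lea\eps^{-3},\qquad\|(1-\Pi_{J'})u\|_{\mathcal B}\le C(J')^{1-M}\quad\text{for }J'\ge\eps^{-2}.
\end{equation}
Since $\frac d{dt}\int|u_{n-1}|^2=-2\ip{F(u_{n-1}),iu_{n-1}}$, the mass of $u_{n-1}$ is constant up to $CJ^{-M}$. Let $u^\flat=\Pi_Ku$. Then the spatial mean of $\ka(2|u^\flat|^2-1)-\bar\mu$ differs from $\bar a$ by at most $JK^{-M}$ at every time.

Let $a^\circ$ be $2\ka|u^\flat|^2$ minus its spatial mean, and put
\[
\mathsf D=-i\pa_t-\De+\bar a,\qquad\cW w=a^\circ w+\ka(u^\flat)^2\bar w .
\]
Expand $|u|^2u$ in $u^\flat$ and $u-u^\flat$, and consider the modes $|l|\ge J/2$. In every term that contributes to them, one factor has frequency at least $J/6$. By \eqref{tail}, the terms with a second factor $u-u^\flat$ are at most $J^{4-M}K^{-M}$. So on these modes
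\begin{equation}\label{para}
F(u)=\mathsf Du+\cW u+e,\qquad\|e\|_2\le J^{5-M}K^{-M}.
\end{equation}

For $1\le j\le K$ let $Q_j$ be the projection onto $J-2jK\le|l|\le J$. Split the range of $Q_K$ into the subspace where $l>0$ and the values lie in the range of $P_J$, and its orthogonal complement. On the subspace, $|\mathsf D|\ge\frac12J^{-4\ga}$ by \eqref{mel}. On the complement, $|\mathsf D|\ge\frac12J^{10\ga}$.

By \eqref{tail}, $\|\cW\|+\sup_t\|a^\circ\|_{C^{1/4}}\le J^\ga$. The term with $\bar w$ reverses the sign of $l$. So by Proposition~\ref{prop:bar}\,b), the compression of $\cW$ to the subspace has norm at most $J^{-9\ga}$. Hence
\[
\big\||\mathsf D|^{-1/2}Q_K\cW Q_K|\mathsf D|^{-1/2}\big\|\le C(J^{-5\ga}+J^{-2\ga})\le\tfrac12 .
\]
The operator $\cW$ changes $|l|$ by at most $2K$, so $Q_j\cW u=Q_j\cW Q_{j+1}u$. Put $x_j=\||\mathsf D|^{1/2}Q_ju\|_2$. From $Q_jF(u)=0$ and \eqref{para} we get
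\[
x_j\le\tfrac12x_{j+1}+CJ^{2\ga}\|e\|_2\quad(j<K),\qquad x_K\le J^2 .
\]
Thus $\|Q_1u\|_2\le CJ^{4\ga}\|e\|_2+CJ^32^{-K}$. Finally $F(u)=(1-\Pi_J)(\cW Q_1u+e)$, so that
\begin{equation}\label{res}
\|F(u)\|_2\le CJ^{6-M-\ga M}.
\end{equation}
Since $\ga M=20$, this proves (ii).

\step4{The limit}
For $\ka\in\bigcap\cC_n$ the functions $u_n$ converge to a $T$-periodic solution $u$ of $F(u)=0$. The excluded part of $I$ has measure at most $C\eps^{20}=C\ka^{-10}$. This is summable over the unit intervals $I$.

Fix such a $\ka$, and suppose that $|v_n|_\De\le CJ_n^{-M'}$ for all $n$ and some $M'\ge M$. Then \eqref{tail} holds with $M'$ in place of $M$. Since $F(u_{n-1})=\ka(1-\Pi_{J_{n-1}})|u_{n-1}|^2u_{n-1}$ for $n\ge2$, also $\|F(u_{n-1})\|_2\le CJ_n^{1-M'}$. Step 3 now gives \eqref{res} with $M'$, and Step 2 gives $|v_{n+1}|_\De\le CJ_{n+1}^{-M'-9}$. By induction, $u\in C^\infty(\R,D(\De))$. Elliptic regularity shows that $u$ is smooth in $\R\times\Om$.

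By \eqref{man} and (i), the difference $w=u-e^{-i\Theta}U(a(t))$ satisfies $\|w\|_\infty\lea\eps^{1+\al}$. Moreover $\|\pa_tu\|_\infty\lea\eps^{-1}$. The equation and \eqref{RU} therefore give $|\De w|\lea\eps^{-1}$ for $r\le r_0$. So $w$ is small in $C^1$ in the variable $y$. Since $|U|\ge c\min(1,r/\eps)$ and $W$ has a nondegenerate zero, $u$ has exactly one zero near each $a_k(t)$ and no others. This zero is nondegenerate, has degree $\Ga_k$, and lies at distance $\lea\eps^{2+\al}$ from $a_k(t)$. With $a=z+O(\eps^2)$ we obtain a) and b).

Finally put $\ka'=\ka+\bar\mu(\ka)$. Then $(\ka/\ka')^{1/2}u$ solves (GP) with $\eps^{-2}=\ka'$. We have $|\ka'/\ka-1|\le C\eps^2$, which does not affect a) and b). Since $d\ka'/d\ka\to1$, the excluded set still has finite measure. This proves Theorem~\ref{thm}.\qed

\begin{proof}[Proof of Corollary~\ref{cor}]
Let $\si$ be the cyclic permutation. Rescale as in \cite[Section 3]{BD}, and represent a $(T_r/N,\si)$-periodic variation by its first component. The linearized equation along $z^r$ becomes
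\[
(\mathcal L_r+r^2\mathcal K_r)\xi=0,\qquad\xi\in H^1(\R/2\pi\Z,\C).
\]
Here $\mathcal L_r$ comes from the time derivative and the logarithmic interaction. It is symmetric, annihilates constants, and converges as an operator $H^1\to L^2$ to a Fredholm operator $\mathcal L_0$. By \cite[Lemma 4.1]{BD}, $\ker\mathcal L_0=\C\oplus\R ie^{it}$.

The operator $\mathcal K_r$ comes from the Hessian of $\sum_{j,k}g(z_j,z_k)$ and is uniformly bounded on $L^2$. On constants, its quadratic form converges to a nonzero multiple of $D^2h(a_0)$.

Suppose that the kernel has dimension at least two. Then it contains a nonzero element $b+\xi'$ with $b\in\C$ and $\xi'\perp\ker\mathcal L_0$. The equation gives $\|\xi'\|_{H^1}\le Cr^2|b|$. Testing it with constants gives $D^2h(a_0)b=o(|b|)$ as $r\to0$. For small $r$ this forces $b=0$ and $\xi'=0$, a contradiction. So $z^r$ is nondegenerate.

In a bounded convex domain, $h$ has a nondegenerate minimum by \cite[Theorem 3.1]{CF}. This gives the last statement.
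\end{proof}

\end{document}
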